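# On cuspidal Eisenstein series for Kac-Moody groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cuspidal Eisenstein series attached to maximal parabolic subgroups of loop groups are entire. Carbone, Lee and Liu extended this to the Kac-Moody groups whose parabolic subgroup has a combinatorial property, called RD. We prove entirety without this hypothesis, for every Kac-Moody group, every global field and every parabolic subgroup that is maximal among those with a finite-dimensional Levi factor. For the other parabolic subgroups with finite-dimensional Levi factor, we prove the meromorphic continuation and functional equations of unramified cuspidal series over number fields. One auxiliary estimate adapts to rational flags the path counting used by Hébert and Philippe for affine $R$-polynomials.

## 1 Introduction

### 1.1 The reductive setup and its known extensions

**Reductive groups.** A cusp form on a Levi subgroup of a reductive group defines an Eisenstein series, which converges when its parameter $\lambda$ is dominant enough. Langlands proved that it continues meromorphically to all $\lambda$ and satisfies functional equations ([La], [MW]).

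**Loop groups.** Garland studied the convergence and continuation of the series induced from the Borel subgroup of a loop group [Ga]. Cuspidal series attached to maximal parabolic subgroups behave differently from their reductive analogues: they are entire. This is due to Braverman and Kazhdan over function fields (see [BK]) and to Garland, Miller and Patnaik over $\mathbb Q$ [GMP].

**Beyond affine type.** Carbone, Lee and Liu proved entirety for symmetric hyperbolic matrices of rank 2 [CLL1]. They then treated nonsingular symmetrizable matrices and maximal parabolic subgroups with Property RD [CLL2]. These results concern unramified forms over $\mathbb Q$, and in general they hold for almost every group element. Entirety without Property RD was left open. Convergence for dominant parameters is studied in [CGLLM] and [LLO]. In indefinite type, we know of no continuation theorem for parabolic subgroups that are neither minimal nor maximal.

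### 1.2 Cuspidal Eisenstein series in the Kac-Moody case

Let $\mathbb G$ be a split Kac-Moody group over a global field $F$, with simple roots $(\alpha_i)_{i\in I}$ and Weyl group $W$. We do not assume that it is symmetrizable. Let $\mathbb A$ be the standard apartment, $\mathring{\mathscr T}\subset\mathbb A$ the open Tits cone, and $H$ the adelic Iwasawa projection to $\mathbb A$.

A subset $J\subset I$ is *spherical* if $W_J$ is finite, that is, if the Levi factor $M_J$ of $P_J$ is finite-dimensional. For a cuspidal section $\varphi$ of type $J$ and $\lambda\in\mathbb A^*_{J,\mathbb C}$ (see Section 2), set

$$E(\varphi,\lambda,g)=\sum_{\gamma\in P_J(F)\backslash\mathbb G(F)}\varphi(\gamma g)\,e^{(\lambda+\rho_J)(H(\gamma g))}.\tag{1.1}$$

As in the works above, we assume throughout that $H(g)\in\mathring{\mathscr T}$.

**Entirety.** Our first result allows ramified cusp forms and holds for every such $g$.

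**Theorem 1.1.** *Suppose that $J$ is maximal among the spherical subsets of $I$. Then (1.1) converges absolutely for every $\lambda$, and its sum is entire. It is bounded by $\exp(Cr\log^2r)$, where $r=2+|\operatorname{Re}\lambda|$. If $F$ is a function field, only finitely many of its terms are non-zero.*

When $W$ is infinite, this covers every maximal parabolic subgroup with finite-dimensional Levi factor, including the nine such subgroups of each of $E_{10}$ and $E_{11}$. It also gives entire series in several variables, since $I\setminus J$ may be large.

**Meromorphic continuation.** Let $J$ be any spherical subset. Let $\Psi$ be the set of positive real roots $\beta\notin\Phi_J$ such that $s_\beta$ and $W_J$ generate a finite group. Set

$$\Omega_J=\{\sigma\in\mathbb A_J^*\mid \exists\,\eta>0,\ \sigma(\beta^\vee)\ge\eta\,\rho(\beta^\vee)\text{ for all but finitely many }\beta\in\Psi\}.$$

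This open convex cone contains the intersection of $\mathbb A_J^*$ with the open Tits cone of $\mathbb A^*$. It is all of $\mathbb A_J^*$ when $W_J$ has finite normalizer in $W$.

**Theorem 1.2.** *Let $F$ be a number field and let $\varphi$ be unramified. Then (1.1) converges when the $\operatorname{Re}\lambda(\alpha_i^\vee)$, $i\notin J$, are large. It extends meromorphically to $\operatorname{Re}\lambda\in\Omega_J$. If $w\in W$ sends the $\alpha_j$, $j\in J$, to simple roots, then*

$$E(\varphi,\lambda,g)=E(\mathcal M(w,\lambda)\varphi,w\lambda,g),$$

*where $\mathcal M(w,\lambda)$ is the intertwining operator.*

The continuation is given by the explicit series (5.3).

**Paths and their lifts.** To define affine $R$-polynomials, Hébert and Philippe [HP], following [GR] and [Mu], send segments of a masure to folded paths in $\mathbb A$. A sign condition on the folds yields an order relation, and hence finiteness. The lifts of a path are then counted by multiplying local contributions.

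We borrow this last step for Proposition 3.3, though none of their theorems. The map $\gamma\mapsto H(\gamma g)$ sends galleries of the building of $\mathbb G(F)$ to sequences in $\mathbb A$ whose steps are affine reflections with a sign condition. Our finiteness statement is Theorem 3.1: far from the base point, a path cannot end near the dominant chamber. Local counts in panels then bound the number of lifts.

Two other ideas come from earlier work. Using the decay of cusp forms to offset the growth of the character is the strategy of [GMP]. Formula (5.3) is modelled on Arthur's inversion formula [Ar1, Lemma 1.5], and truncation was brought to loop groups by Garland.

**Going further.** We do not prove that $\Omega_J$ is the largest possible cone. Theorem 1.2 is proved only for unramified forms over number fields, and infinite-dimensional Levi factors are not considered.

**Organization of the paper.** Section 2 attaches paths to galleries. Section 3 proves the finiteness results. Theorem 1.1 is proved in Section 4 and Theorem 1.2 in Section 5.

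## 2 The standard apartment and rational chambers

### 2.1 Definitions and notations

**Root data.** We fix a Kac-Moody root datum with cocharacter lattice $Y$, whose simple roots and simple coroots are both linearly independent. Set $\mathbb A=Y\otimes\mathbb R$, and fix norms on $\mathbb A$ and $\mathbb A^*$. Let $\Phi=\Phi^+\sqcup-\Phi^+$ be the set of real roots, and let $\operatorname{Inv}(w)=\{\beta\in\Phi^+\mid w\beta<0\}$. Choose $\rho$ and $\rho^\vee$ with $\rho(\alpha_i^\vee)=\alpha_i(\rho^\vee)=1$ for all $i$. Set $V_+=\sum\mathbb R_{\ge0}\alpha_i^\vee$, and write $x\le y$ if $y-x\in V_+$.

We use the following facts, in $\mathbb A$ and in $\mathbb A^*$ [Kac, Proposition 3.12 and Theorem 4.3].

- If $x$ is dominant, then $wx\le x$ for all $w$. Such an $x$ lies in $\mathring{\mathscr T}$ if and only if $\{i\mid\alpha_i(x)=0\}$ is spherical.
- On a point of the Tits cone, almost all positive roots are non-negative. So if $x\in\mathring{\mathscr T}$, there is $\eta>0$ with $\beta(x)\ge\eta\beta(\rho^\vee)$ for almost all $\beta\in\Phi^+$.
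- *Vinberg's criterion.* Let $K\subset I$ be connected. Let $\delta=\sum_{i\in K}\delta_i\alpha_i^\vee$, with all $\delta_i>0$, satisfy $\alpha_i(\delta)\ge0$ for $i\in K$. Then $K$ is affine if these numbers all vanish, and spherical otherwise.

**Spherical subsets.** Let $Q$ be spherical, and write $\Pi_Q=\{\alpha_j\mid j\in Q\}$. Then $\mathbb A=\mathbb A_Q\oplus V_Q$, where $\mathbb A_Q=\bigcap_{j\in Q}\ker\alpha_j$ and $V_Q=\sum_{j\in Q}\mathbb R\alpha_j^\vee$. We write $x=x_Q+x^Q$ accordingly, so that $x_Q$ is the $W_Q$-average of $x$. We identify $\mathbb A_Q^*$ with the space of forms vanishing on $V_Q$.

Let $\rho_Q(x)=\rho(x_Q)$. Then $\rho-\rho_Q$ is the half-sum of $\Phi_Q^+$, and $\rho_Q(\alpha_i^\vee)\ge1$ for $i\notin Q$. Define linear forms $f_{Q,i}$, for $i\in I$, by

$$x^Q=\sum_{j\in Q}f_{Q,j}(x)\alpha_j^\vee,\qquad f_{Q,i}(x)=\alpha_i(x_Q)\quad(i\notin Q).$$

For fixed $Q$ they are linearly independent, and each is a non-negative combination of simple roots. For $i\notin Q$, the form $f_{Q,i}-\alpha_i$ lies in the span of $\Pi_Q$.

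**Lemma 2.1.** *Let $Q$ be spherical, $i\notin Q$ and $Q'=Q\cup\{i\}$.*

1. *If $Q'$ is spherical, then $f_{Q',i}$ is a positive multiple of $f_{Q,i}$. On their common kernel, $f_{Q',j}=f_{Q,j}$ for all $j$.*
2. *Otherwise $f_{Q,i}\le0$ on $V_+$, and $f_{Q,i}>0$ on the dominant points of $\mathring{\mathscr T}$.*

*Proof.* 1. We have $x_Q=x_{Q'}+f_{Q',i}(x)(\alpha_i^\vee)_Q$. Moreover $\alpha_i((\alpha_i^\vee)_Q)>0$, by positive definiteness in finite type. Both claims follow.

2. The form $f=f_{Q,i}$ is the $W_Q$-average of $\alpha_i$ and vanishes on $V_Q$. Its support is therefore the connected component of $i$ in $Q'$, which is not spherical. This gives the second claim. Vinberg's criterion gives $f(\alpha_i^\vee)\le0$, and $f(\alpha_k^\vee)\le0$ is clear for $k\notin Q'$. ∎

### 2.2 Adelic groups and cuspidal sections

**Local groups.** Let $\mathbb G$ be the Tits functor, with torus $\mathbb T$ and Borel subgroup $B=\mathbb TU$. For a place $v$, let $G_v$ be $\mathbb G(F_v)$ or one of its usual completions along $U$, such as Mathieu's [Mar, Chapter 8]. Let $U_v$ be the corresponding version of $U(F_v)$. We only use the following properties:

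- $G_v=U_v\mathbb G(F_v)$ and $U_v\cap\mathbb G(F_v)=U(F_v)$;
- for spherical $Q$, we have the Levi decomposition $U_v=U_v^Q\rtimes(U\cap M_Q)(F_v)$, with $U_v^Q$ normalized by $M_Q(F_v)$.

Let $K_v$ be generated by the maximal compact subgroup of $\mathbb T(F_v)$ and the standard maximal compact subgroups of the fundamental $SL_2(F_v)$'s. The Bruhat decomposition and the case of $SL_2$ give $G_v=U_v\mathbb T(F_v)K_v$. Define $H_v:G_v\to\mathbb A$ by $\chi(H_v(utk))=\log|\chi(t)|_v$ for all characters $\chi$.

This is well defined. At a finite place, $K_v$ fixes the origin of the masure, and $H_v(g)$ is a fixed multiple of the retraction of $g\cdot0$ centered at $+\infty$ ([GR], [Ro]). At an infinite place, $K_v$ is fixed by the compact involution, which exchanges $B$ and its opposite. Hence $K_v\cap B(F_v)$ lies in the compact part of $\mathbb T(F_v)$.

**Global groups.** Let $\mathbf A$ be the adele ring of $F$ and $G_{\mathbf A}$ the restricted product of the $G_v$ with respect to the $K_v$. Set $\mathbf K=\prod K_v$, $U^Q_{\mathbf A}=G_{\mathbf A}\cap\prod U_v^Q$ and $H=\sum H_v$. Then $\mathbb G(F)\subset G_{\mathbf A}=U^Q_{\mathbf A}M_Q(\mathbf A)\mathbf K$. By the product formula, $H$ is left $B(F)$-invariant.

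**Definition 2.2.** A *cusp form* on $M_J$ is a bounded cuspidal automorphic form on $M_J(F)\backslash M_J(\mathbf A)$.

A *cuspidal section of type $J$* is a left $U^J_{\mathbf A}$-invariant function $\varphi$ on $G_{\mathbf A}$ such that the functions $m\mapsto\varphi(mk)$, $k\in\mathbf K$, form a bounded subset of a finite-dimensional space of cusp forms.

Over a number field, $\varphi$ is *unramified* if it is right $\mathbf K$-invariant and invariant under the identity component of the center of $M_J(F_\infty)$.

A function on $M_J(\mathbf A)$ that is invariant under the standard maximal compact subgroup extends to $G_{\mathbf A}$ by $\varphi(umk)=\varphi(m)$. Indeed, if $um\in\mathbf K$, then $H(ym)=H(y)$ for all $y\in M_J(\mathbf A)$. By the Cartan decomposition, $m$ then lies in that compact subgroup.

### 2.3 From galleries to paths

We now fix $g$ with $H(g)\in\mathring{\mathscr T}$, and let $x_0$ be the dominant point of $W\cdot H(g)$. The letters $C$ and $\eta$ denote large and small positive constants. They may depend on the fixed data and change from line to line.

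The *chambers* are the elements of $B(F)\backslash\mathbb G(F)$, and $c_0$ is the trivial coset. Residues of type $Q$ correspond to cosets $P_Q(F)\gamma$, and a residue of type $\{i\}$ is an *$i$-panel*. Set $h(B(F)\gamma)=H(\gamma g)$. The next lemma rests on a classical computation in $SL_2$ (compare [CGLLM, §4]).

**Lemma 2.3.**

1. *If $c\ne c'$ lie in the same $i$-panel, then $h(c')=s_ih(c)-t\alpha_i^\vee$ with $t\ge0$.*
2. *Let a minimal gallery of type $(i_1,\dots,i_l)$ go from $c$ to $c'$, with parameters $t_1,\dots,t_l$ as in 1. Let $w=s_{i_l}\cdots s_{i_1}$. Then $h(c')\le wh(c)$ and $\rho(wh(c)-h(c'))\ge\sum t_k$.*

*Proof.* Write $c=B(F)\gamma$ and $c'=B(F)\dot s_ix_i(b)\gamma$ with $b\in F$. Write $\gamma g=u\,x_i(r)\,a\,k$ with $u\in U^{\{i\}}_{\mathbf A}$, $r\in\mathbf A$, $a\in\mathbb T(\mathbf A)$ and $k\in\mathbf K$. Put $r'=(b+r)/\alpha_i(a)$. Then

$$h(c')=s_ih(c)+H(\dot s_ix_i(r'))=s_ih(c)-\sum_v\log\|(1,r'_v)\|_v\;\alpha_i^\vee,$$

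and each local norm is at least 1. Iterating gives $h(c')=wh(c)-\sum t_k\,s_{i_l}\cdots s_{i_{k+1}}\alpha_{i_k}^\vee$. These coroots are positive because the word is reduced. ∎

Each step of the path is thus the reflection in an affine hyperplane $\alpha_i=-t$, with $t\ge0$. Starting from $c_0$, we get $h(c)\le x_0$ for all $c$. We write

$$x_0-h(c)=\sum_i d_i(c)\alpha_i^\vee,\qquad N(c)=\sum_i d_i(c),$$

and call $N(c)\ge0$ the *depth* of $c$.

**Reduced chambers.** Let $R$ be a residue of spherical type $Q$. By reduction theory for $M_Q$ [MW, I.2.1], it contains a chamber $c_R$ with $\alpha_j(h(c_R))\ge-C_F$ for all $j\in Q$. The constant $C_F$ does not depend on $R$. We fix such a chamber and set

$$a(R)=\max\big(0,\max_{j\in Q}\alpha_j(h(c_R))\big),\qquad h(R)=h(c)_Q,\qquad N(R)=\rho_Q(x_0-h(c)).$$

The last two do not depend on $c\in R$, and $h(R)\le x_0$. From the description of $\rho-\rho_Q$ we get

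$$N(c_R)\le N(R)+C,\qquad N(R)\le CN(c_R).\tag{2.1}$$

If $R$ is an $i$-panel and $c\in R$, then $2(N(c)-N(c_R))=\alpha_i(h(c_R)-h(c))$. Hence

$$\sum_{c\in R}e^{-3(N(c)-N(c_R))}\le C.\tag{2.2}$$

Indeed, this sum is a convergent spherical Eisenstein series of $PGL_2$ divided by its leading term, and it is evaluated on a Siegel set.

## 3 Finiteness results for paths

### 3.1 End points near the dominant chamber

**Theorem 3.1.** *There is a constant $C$ with the following property. If $r\ge1$ and $c$ is a chamber with $\alpha_i(h(c))\ge-r$ for all $i\in I$, then $N(c)\le Cr^2$.*

*Proof.* Suppose not. Take a sequence of pairs $(c,r)$ with $N/r^2\to\infty$, where $N=N(c)$, and write $x=h(c)$. We may assume that $(x_0-x)/N$ tends to some $\kappa=\sum\kappa_i\alpha_i^\vee\in V_+\setminus\{0\}$. Then $\alpha_i(\kappa)\le0$ for all $i$.

Let $K$ be a connected component of the support of $\kappa$, and let $\partial K$ be the set of its neighbours in $I\setminus K$. Then $d_j(c)=o(N)$ for $j\in\partial K$. Let $\delta=\sum_{i\in K}\delta_i\alpha_i^\vee$ be a multiple of the $K$-part of $\kappa$ with all $\delta_i\ge1$. We have $\alpha_i(\delta)\le0$ for all $i$, and $\alpha_j(\delta)\le-1$ for $j\in\partial K$.

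*Step 1: for large $N$, there is $v\in W_K$ such that some coordinate of $vx-x$ is at least $\eta N$.*

Set

$$p=N(c_0)+1+2\sum_{j\in\partial K}d_j(c)=o(N),\qquad z=x_0-\sum_{j\in\partial K}d_j(c)\alpha_j^\vee-p\delta.$$

By the inequalities on $\delta$, the point $z$ is dominant. Let $c'$ be the projection of $c_0$ on the residue of type $I\setminus\partial K$ containing $c$. Then $d_j(c')=d_j(c)$ for $j\in\partial K$.

Suppose that $d_i(c')\ge p\delta_i$ for all $i\in K$. Then $z-h(c')$ is a non-negative combination of the $\alpha_i^\vee$ with $i\notin\partial K$. Let $w$ be attached to a minimal gallery from $c'$ to $c_0$. Since $c'$ is the projection, $w$ keeps these coroots positive. Lemma 2.3 gives

$$h(c_0)\le wh(c')\le wz\le z.$$

Hence $N(c_0)\ge p$, which is false. So $d_i(c')<p\delta_i$ for some $i\in K$. The $i$-th coordinate of $h(c')-x$ is then at least $\kappa_iN-o(N)$.

By Lemma 2.3 again, $h(c')\le v'vx$, where $v\in W_K$ and $v'\in W_{I\setminus(K\cup\partial K)}$. The factor $v'$ does not change the $i$-th coordinate. This proves Step 1.

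*Step 2: $K$ is affine.*

Let $K_0=\{i\in K\mid\alpha_i(\delta)=0\}$, and suppose that $K_0\ne K$. Let $K_1$ be a component of $K_0$, and let $\delta'$ be the $K_1$-part of $\delta$. For $i\in K_1$ we have $\alpha_i(\delta')=-\alpha_i(\delta-\delta')\ge0$. Since $K$ is connected, one of these inequalities is strict. By Vinberg's criterion, $K_0$ is spherical.

Choose $v_0\in W_{K_0}$ with $\alpha_i(v_0x)\ge0$ for $i\in K_0$. Since $\alpha_i(x)=o(N)$ for these $i$, we have $v_0x-x=o(N)$. For $i\in K\setminus K_0$, the ratio $\alpha_i(x)/N$ has a positive limit, so eventually $\alpha_i(v_0x)>0$. Thus $v_0x$ is dominant for $K$, and $vx\le v_0x$. This contradicts Step 1. Hence $K_0=K$, and $K$ is affine.

*Step 3: the coordinates of $vx-x$ are at most $Cr^2$.*

Affine matrices are symmetrizable. So $\mathbb A$ has a $W_K$-invariant symmetric form with $(y,\alpha_i^\vee)=e_i\alpha_i(y)$ and $e_i>0$ for $i\in K$. On $V_K$ it is positive semi-definite with kernel $\mathbb R\delta$. The linear form $(\cdot,\delta)$ is non-positive on $V_+$, so $(x,\delta)\ge(x_0,\delta)>0$.

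We may therefore choose $x'\in\mathbb A$ with $(x',\delta)=(x_0,\delta)$ and $-r\le\alpha_i(x')\le\alpha_i(x)$ for $i\in K$. These conditions force $|\alpha_i(x')|\le Cr$ for $i\in K$. For a reduced word $v=s_{i_1}\cdots s_{i_l}$, we have

$$vx-x=-\sum_k\alpha_{i_k}(x)\,s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}^\vee.$$

Hence $vx-x\le u$, where $u=vx'-x'$.

Write $u=u'+t\delta$, with $u'$ in a fixed complement of $\mathbb R\delta$ in $V_K$. Invariance gives $2(x',u)+(u,u)=0$, and so

$$2t\,(x_0,\delta)\le Cr|u'|-\eta|u'|^2.$$

Each coordinate of $u$ is thus at most $Cr|u'|-\eta|u'|^2$ (with new constants), which is at most $Cr^2$. This contradicts Step 1. ∎

**Corollary 3.2.** *Let $R$ be a residue of spherical type $Q$ with $\alpha_i(h(R))\ge-1$ for all $i\notin Q$. Then $N(R)\le C(1+a(R))^2$.*

*Proof.* For $i\notin Q$ we have $\alpha_i(h(R))=f_{Q,i}(h(c_R))$. Hence $\alpha_i(h(c_R))\ge-C(1+a(R))$ for all $i\in I$. Apply Theorem 3.1 and (2.1). ∎

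### 3.2 Counting the lifts

**Proposition 3.3.** *There is $b_0$ such that $\sum_ce^{-b_0N(c)}$ and $\sum_Re^{-b_0N(R)}$ converge, where $R$ runs over the spherical residues.*

*Proof.* We first show that only finitely many chambers have depth at most a given $N_0$. Join $c_0$ to such a chamber by a minimal gallery. By Lemma 2.3, its element $w$ satisfies $\rho(x_0-wH(g))\le N_0$, and its parameters satisfy $t_k\le N_0$. The quantity

$$\rho(x_0-w'x_0)=\sum_{\beta\in\operatorname{Inv}(w')}\beta(x_0)$$

tends to infinity with the length of $w'$. So there are finitely many possible types. By (2.2), each step of the path has finitely many lifts with $t_k\le N_0$. This proves the claim.

By Theorem 3.1, we can choose $N_0$ so that each chamber $c$ with $N(c)>N_0$ has $\alpha_i(h(c))\le-C_F-2$ for some $i$. Let $c^+$ be the reduced chamber of its $i$-panel. Then $N(c^+)\le N(c)-1$. Iterating $c\mapsto c^+$ joins every chamber to the finite set $\{N\le N_0\}$.

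By (2.2), for each chamber $c'$ and for $b_0$ large,

$$\sum_{c\,:\,c^+=c'}e^{-b_0(N(c)-N(c'))}\le C|I|\,e^{3-b_0}\le\tfrac12.$$

Multiplying these local bounds along the galleries gives $\sum_ce^{-b_0N(c)}\le2\,\#\{N\le N_0\}$. The statement for residues follows from (2.1). ∎

In particular, (1.1) converges absolutely when the $\operatorname{Re}\lambda(\alpha_i^\vee)$, $i\notin J$, are large.

## 4 Entirety

### 4.1 Decay in the cusps

Let $F$ be a number field of degree $n$, and let $Q$ be spherical. For a function $\psi$ on $M_Q(F)\backslash M_Q(\mathbf A)$ and $Q'\subset Q$, let $\psi_{Q'}$ be its constant term along $P_{Q'}\cap M_Q$.

The next lemma is the usual rapid decay argument [MW, I.2.10], with the dependence on the order of differentiation made explicit. For cusp forms, estimates of this kind appear in [KO] and [GMP].

**Lemma 4.1.** *Let $\psi$ be smooth and right invariant under a fixed compact open subgroup of $M_Q(\mathbf A_f)$. Suppose that*

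$$|X^k\psi(y)|\le C_0^k\,k!\;e^{r(1+|H(y)|)}\tag{4.1}$$

*for all $y$, all $k\ge0$ and all $X$ in the unit ball of $\operatorname{Lie}M_Q(F_\infty)$. Let $j\in Q'\subset Q$, and let $y$ satisfy $\alpha_l(H(y))\ge-C_0$ for all $l\in Q'$. Then*

$$|\psi_{Q'}(y)-\psi_{Q'\setminus\{j\}}(y)|\le C\exp\big(r(1+|H(y)|)-\eta\,e^{\alpha_j(H(y))/n}\big),$$

*with $C$ and $\eta$ independent of $r$, $\psi$ and $y$.*

*Proof.* Both sides are left invariant under $(B\cap M_Q)(F)$ and under the adelic unipotent radical of $P_{Q'}\cap M_Q$. We may thus assume that $y=ty'$, where $y'$ lies in a fixed compact set and $t\in Y\otimes\mathbb R_{>0}$ is embedded diagonally at infinity, with $H(t)=H(y)$.

Let $\beta_1,\dots,\beta_m$ be the roots of $\Phi^+_{Q'}$ involving $\alpha_j$, listed by decreasing height. Each satisfies $\beta_l(t)\ge\eta e^{\alpha_j(H(y))/n}$. Let $\psi_l$ be the average of $\psi_{Q'}$ over the adelic quotient of $U_{\beta_1}\cdots U_{\beta_l}$. Thus $\psi_0=\psi_{Q'}$ and $\psi_m=\psi_{Q'\setminus\{j\}}$.

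The function $u\mapsto\psi_{l-1}(x_{\beta_l}(u)y)$ factors through a fixed torus quotient of $F\backslash\mathbf A$, and its mean is $\psi_l(y)$. Put $D=e^{r(1+|H(y)|)}$. By (4.1), its $k$-th directional derivatives are at most $D\,k!\,(C/\beta_l(t))^k$. Integrate by parts $k$ times and optimize in $k$. The Fourier coefficient at $\chi\ne0$ is then at most $CD\exp(-\eta|\chi|\beta_l(t))$. Summing over $\chi$ and $l$ gives the result. ∎

To check (4.1) we use analytic elliptic regularity [MN]: bounded families of solutions of a fixed elliptic equation with analytic coefficients satisfy uniform Cauchy estimates on compact sets.

A finite-dimensional space of cusp forms is killed by a non-zero polynomial in a left invariant Laplacian $\Delta$ of $M_Q(F_\infty)$. Applying the estimates to all left translates shows that a bounded family of cusp forms satisfies (4.1), up to a constant factor, with $r=0$.

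### 4.2 Proof of Theorem 1.1

For every $i\notin J$, the set $J\cup\{i\}$ is not spherical. By Lemma 2.1, every residue $R$ of type $J$ satisfies

$$\alpha_i(h(R))=f_{J,i}(h(c_R))\ge f_{J,i}(x_0)>0.$$

Corollary 3.2 then gives $a(R)\ge\eta\sqrt{N(R)}-C$. To evaluate the term of (1.1) indexed by $R$, we take $\gamma$ representing $c_R$.

Suppose that $F$ is a function field. Cusp forms are then compactly supported modulo the center [MW, I.2.9]. So $a(R)$, and hence $N(R)$, is bounded on the non-zero terms. By Proposition 3.3, there are finitely many of them.

Suppose that $F$ is a number field. Apply Lemma 4.1 with $Q'=Q=J$ and with $j$ maximizing $\alpha_j(h(c_R))$. The proper constant terms vanish, so the term indexed by $R$ is at most

$$\exp\big(Cr(1+N(R))-\eta\,e^{\eta\sqrt{N(R)}}\big),\qquad r=2+|\operatorname{Re}\lambda|.$$

This is at most $e^{-b_0N(R)}$ once $N(R)\ge C\log^2r$. In all cases it is therefore at most $\exp(Cr\log^2r-b_0N(R))$. By Proposition 3.3, the series converges normally when $\operatorname{Re}\lambda$ is bounded, with the stated bound. ∎

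## 5 Truncation and meromorphic continuation

In this section $F$ is a number field and $\varphi$ is unramified of type $J$. The letters $L$, $Q$ and $Q'$ denote spherical subsets.

### 5.1 Prerequisites

**The groupoid of $J$.** Let $\mathcal W=\{w\in W\mid w\Pi_J\subset\Pi_I\}$, and define $wJ$ by $w\Pi_J=\Pi_{wJ}$. Let $w_L$ be the longest element of $W_L$. If $L=wJ$, $i\notin L$ and $L\cup\{i\}$ is spherical, the *elementary move* $s_{L,i}=w_{L\cup\{i\}}w_L$ sends $\Pi_L$ to simple roots. Its inversion set is $\Phi^+_{L\cup\{i\}}\setminus\Phi_L$.

By [BH], each $w\in\mathcal W$ is a product of elementary moves whose lengths add up. Moreover, all relations between the moves follow from relations inside finite groups $W_Q$.

Set $D(w)=\{i\mid w^{-1}\alpha_i<0\}$ and

$$\mathcal W^Q=\{w\in\mathcal W\mid wJ\subset Q,\ D(w)\cap Q=\emptyset\}.$$

If $u\Phi_J\subset\Phi_Q$, then the minimal element $w$ of $W_Qu$ lies in $\mathcal W^Q$. Indeed, $w^{-1}\Phi_Q^+\subset\Phi^+$, so for $j\in J$ the root $w\alpha_j$ is positive and cannot be a sum of several simple roots.

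**Reductive Eisenstein series.** For each $L=wJ$, we choose a finite-dimensional space $\mathcal A_L$ of unramified sections of type $L$, with $\varphi\in\mathcal A_J$. We define these spaces by finite sets of infinitesimal characters that correspond under all diagram isomorphisms between the sets $L$.

For $\psi\in\mathcal A_L$, $\nu\in\mathbb A^*_{L,\mathbb C}$ and $Q\supset L$, set

$$\psi[\nu](y)=\psi(y)e^{(\nu+\rho_L)(H(y))},\qquad E^Q(\psi,\nu,y)=\sum_{\delta\in P_L(F)\backslash P_Q(F)}\psi[\nu](\delta y).$$

Up to the factor $e^{\rho_Q(H(y))}$, this is an Eisenstein series on $M_Q$. Below, $s$ runs over the elements of $W_Q$ with $s\Pi_L\subset\Pi_Q$, and $b$ is a large constant. We use the following results.

- **(E1)** [MW, II.1.5–II.1.6] If $\operatorname{Re}\nu(\alpha_j^\vee)\ge b$ for $j\in Q\setminus L$, the series converges absolutely. It is then at most $\|\psi\|\exp\big(C(1+|\operatorname{Re}\nu|)(1+|H(y)|)\big)$. The intertwining operator $\mathcal M(s_{L,i},\nu)$ depends only on $z=\nu(\alpha_i^\vee)$. By its integral formula, it is holomorphic and bounded for $\operatorname{Re}z\ge b-1$.
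- **(E2)** [MW, II.1.7, IV.1.8–IV.1.10] The series and the operators $\mathcal M(s,\nu):\mathcal A_L\to\mathcal A_{sL}$ are meromorphic in $\nu$. The operators satisfy the cocycle relation, and $E^Q(\psi,\nu)=E^Q(\mathcal M(s,\nu)\psi,s\nu)$. The constant term along $Q'$ is the sum of the $E^{Q'}(\mathcal M(s,\nu)\psi,s\nu)$ with $sL\subset Q'$ and $D(s)\cap Q'=\emptyset$. A holomorphic factor that removes the poles of all the $\mathcal M(s,\nu)$ removes those of the series.
- **(E3)** [Mü] These operators and series are quotients of entire functions of finite order in $\nu$. The order is bounded independently of $y$.

By (E2) and [BH], products of elementary operators define operators $\mathcal M(w,\lambda)$ for all $w\in\mathcal W$, and these satisfy the cocycle relation.

Let $\theta(z)$ be a canonical product over the poles of the finitely many elementary operators. By (E3), there is an integer $d$ with the following properties. The function $\theta$ and its products with the elementary operators are entire and $O(e^{|z|^d})$. The function $1/\theta$ satisfies the same bound on $\operatorname{Re}z\ge b$. Finally, $\prod_{\beta\in\Phi_Q^+\setminus\Phi_L}\theta(\nu(\beta^\vee))$ times $E^Q(\psi,\nu,y)$, or times any of its constant terms, is entire of order less than $d$.

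**Truncation.** Let $\tau_Q$ be the indicator function of $\{f_{Q,i}>0,\ \forall i\notin Q\}$. For $Q'\subset Q$, let $\hat\tau^Q_{Q'}$ be that of $\{f_{Q,i}>0,\ \forall i\in Q\setminus Q'\}$. For $T\in\mathbb A$, Arthur's truncation on $M_Q$ is the locally finite sum

$$\Lambda^Q\psi(y)=\sum_{Q'\subset Q}(-1)^{|Q\setminus Q'|}\sum_{\delta\in P_{Q'}(F)\backslash P_Q(F)}\hat\tau^Q_{Q'}(H(\delta y)-T)\,\psi_{Q'}(\delta y).$$

Unlike in the usual theory, we take $T$ *small*. We also require $f_{Q,i}(h(c)-T)\ne0$ for all $Q$, $i$ and $c$, which excludes countably many hyperplanes. A residue $R$ of type $Q$ is *active* if $\tau_Q(h(R)-T)=1$.

### 5.2 An expansion over spherical residues

The following lemma replaces Langlands' combinatorial lemma.

**Lemma 5.1.** *Let $T$ be small, let $c$ be a chamber and let $x=h(c)-T$. For every $Q'$,*

$$\sum_{Q\supset Q'}(-1)^{|Q\setminus Q'|}\,\hat\tau^Q_{Q'}(x)\,\tau_Q(x)=\sum_{Q\supset Q'}(-1)^{|Q\setminus Q'|},$$

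*where both sums run over spherical $Q$.*

*Proof.* Let $\mathcal O$ be the open convex cone on which $f_{Q,i}>0$ whenever $Q\cup\{i\}$ is not spherical. By Lemma 2.1, it contains $h(c)-T$ for all $c$ when $T$ is small. It also contains $\rho^\vee$. At $\rho^\vee$ all the forms $f_{Q,i}$ are positive, so the identity holds there.

It remains to show that the left side does not change when $x$ crosses a single hyperplane of the finite arrangement $\{\ker f_{Q,i}\}$ at a point $y\in\mathcal O$. The term of $Q$ can change only if $f_{Q,i}(y)=0$ for some $i\notin Q'$, and this $i$ is then unique. Pair $Q$ with the set obtained by adding or removing $i$. That set is spherical, because $y\in\mathcal O$. By Lemma 2.1, the two terms cancel near $y$. ∎

Fix a bounded convex open set $O$ that contains $b\rho_J$ and whose closure lies in the tube over $\Omega_J$. Constants may now depend on $O$.

For each $w\in\mathcal W$, fix a length-additive product $w=\sigma_l\cdots\sigma_1$ of moves $\sigma_k=s_{L_k,i_k}$. The roots $\beta_k=(\sigma_{k-1}\cdots\sigma_1)^{-1}\alpha_{i_k}$ are distinct elements of $\Psi\cap\operatorname{Inv}(w)$. The factors of $\mathcal M(w,\lambda)$ are evaluated at the numbers $\lambda(\beta_k^\vee)$.

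Set $|w|=1+\sum\rho(\beta_k^\vee)$. Finitely many coroots have a given height, so $l=o(|w|)$. Hence $\sum_we^{-\eta|w|}$ converges for every $\eta>0$. By the description of the inversion set of a move,

$$\lambda-w\lambda=\sum_k\lambda(\beta_k^\vee)\,v_k,\tag{5.1}$$

where the $v_k$ lie in a fixed finite set of non-zero, non-negative combinations of simple roots. In particular $|w\lambda|\le C|w|$ on $O$.

**Lemma 5.2.** *There is $\epsilon>0$ such that, for all small $T$, all active $R$, all $w\in\mathcal W$ and all $\lambda\in O$,*

$$(w\rho_J)(h(R))\le-\epsilon|w|-N(R)+C,\qquad\operatorname{Re}(w\lambda)(h(R))\le-\epsilon|w|+C(1+N(R)).$$

*Proof.* Let $Q$ be the type of $R$. The point $z=h(R)-T_Q$ is dominant. Replacing $h(R)$ by $z$ costs $O(|T|\,|w|)$, so it suffices to prove the bounds at $z$.

For a fixed small $\eta_0$, the set $Z=\{i\mid\alpha_i(z)<\eta_0\}$ is spherical. Otherwise, Lemma 2.1 would give a form $f$ supported in $Z$ with $C\eta_0\ge f(z)\ge f(x_0)-C|T|\ge f(x_0)/2$, which is impossible for small $\eta_0$.

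For each possible $Z$, fix a point $z_Z$ with $\alpha_i(z_Z)=0$ for $i\in Z$ and $\alpha_i(z_Z)=\eta_0$ otherwise. It lies in $\mathring{\mathscr T}$. So $z_Z-\eta\rho^\vee$ lies in the Tits cone, and the forms $w\rho_J$ are bounded above at that point. Therefore

$$(\rho_J-w\rho_J)(z)\ge(\rho_J-w\rho_J)(z_Z)\ge\eta(\rho_J-w\rho_J)(\rho^\vee)-C\ge\eta'|w|-C.$$

The last step uses (5.1) and the fact that $\rho_J$ lies in the open Tits cone. Since $z$ is dominant, $\rho_J(z)\le\rho(z)\le C-N(R)$. This gives the first bound.

Uniformly on $O$, we have $\operatorname{Re}\lambda(\beta^\vee)\ge\eta\rho_J(\beta^\vee)$ for almost all $\beta\in\Psi$. By (5.1),

$$\operatorname{Re}(\lambda-w\lambda)(z)\ge\eta(\rho_J-w\rho_J)(z)-C|z|.$$

As $|z|\le C(1+N(R))$, the second bound follows. ∎

Suppose that $\operatorname{Re}\nu(\alpha_j^\vee)\ge b$ for $j\in Q\setminus L$. Expanding the constant terms in (E2) gives Langlands' formula

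$$\Lambda^QE^Q(\psi,\nu,y)=\sum_s\ \sum_{\delta\in P_{sL}(F)\backslash P_Q(F)}\varepsilon_s(H(\delta y)-T)\,(\mathcal M(s,\nu)\psi)[s\nu](\delta y),\tag{5.2}$$

where

$$\varepsilon_s=\sum_{sL\subset Q'\subset Q\setminus D(s)}(-1)^{|Q\setminus Q'|}\hat\tau^Q_{Q'}.$$

**Lemma 5.3.** *Let $y=\gamma g$, and let $R$ be the residue $P_Q(F)\gamma$. The sum of the absolute values of the terms of (5.2) is at most*

$$C\|\psi\|\exp\big(\operatorname{Re}\nu(h(R))+C|T|\,|\operatorname{Re}\nu|+b_0N(R)\big),$$

*with $C$ independent of small $T$.*

*Proof.* Consider the term $(s,\delta)$. Let $R'\subset R$ be the corresponding residue of type $sL$. Put $x=H(\delta y)-T$ and $u=\sum_{j\in Q\setminus sL}|f_{Q,j}(x)|$.

The number $\varepsilon_s(x)$ is $0$ or $\pm1$. It is non-zero only if, among the $j\in Q\setminus sL$, we have $f_{Q,j}(x)>0$ exactly for $j\in D(s)$. Now $\operatorname{Re}(s\nu)(\alpha_j^\vee)$ is at most $-b$ for $j\in D(s)$, and at least $b$ for the other $j\in Q\setminus sL$. Hence $\operatorname{Re}(s\nu)(x^Q)\le-bu$.

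Also, $\rho_{sL}(H(\delta y))\le C$, and $\mathcal M(s,\nu)$ is bounded. So the term is at most

$$C\|\psi\|\exp\big(\operatorname{Re}\nu(h(R))+C|T|\,|\operatorname{Re}\nu|-bu\big).$$

Finally, $N(R')\le N(R)+C(1+u)$. As $b$ is large, $e^{-bu}\le Ce^{b_0(N(R)-N(R'))}$. Apply Proposition 3.3. ∎

**Proposition 5.4.** *For small $T$ and $\operatorname{Re}\lambda=b\rho_J$, we have*

$$E(\varphi,\lambda,g)=\sum_{Q}\ \sum_{w\in\mathcal W^Q}\ \sum_{\gamma\in P_Q(F)\backslash\mathbb G(F)}\tau_Q(H(\gamma g)-T)\;\Lambda^QE^Q\big(\mathcal M(w,\lambda)\varphi,w\lambda,\gamma g\big).\tag{5.3}$$

*Proof.* Expand each term by (5.2). By (E1), $\|\mathcal M(w,\lambda)\|\le C^l=e^{o(|w|)}$. Lemma 5.3, the first bound of Lemma 5.2 and Proposition 3.3 show that the expanded series converges absolutely, since we may assume $b\ge2b_0$. We may therefore regroup it.

For fixed $Q$, the products $u=sw$ run once over the elements of $\mathcal W$ with $uJ\subset Q$, and $D(s)=D(u)\cap Q$. Fix $u\in\mathcal W$ and a coset $P_{uJ}(F)\gamma$. By Lemma 5.1, the total coefficient of $(\mathcal M(u,\lambda)\varphi)[u\lambda](\gamma g)$ is

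$$\sum_{Q\supset uJ}\ \sum_{uJ\subset Q'\subset Q\setminus D(u)}(-1)^{|Q\setminus Q'|}=\sum_{uJ\subset Q\subset uJ\cup D(u)}(-1)^{|Q\setminus uJ|}.$$

The set $uJ\cup D(u)$ is spherical, because $w_Ju^{-1}$ makes all its simple roots negative. So every intermediate $Q$ occurs in the last sum. The coefficient is thus $1$ if $D(u)=\emptyset$, that is if $u=1$, and $0$ otherwise. ∎

### 5.3 Convergence of the expansion

Let $r_0\ge b$ be a large constant. Let $S$ be the finite set of $\beta\in\Psi$ such that $\operatorname{Re}\lambda(\beta^\vee)\le r_0$ for some $\lambda\in O$. The entire function

$$\Theta(\lambda)=\prod_{\beta\in S}\theta(\lambda(\beta^\vee))$$

is not identically zero. By (E1), $\|\Theta(\lambda)\mathcal M(w,\lambda)\|\le Ce^{o(|w|)}$ on $O$.

Let $w\in\mathcal W^Q$ and $L=wJ$. Let $\psi$ belong to a fixed basis of $\mathcal A_L$ whose elements have infinitesimal characters. For $\lambda\in O$, set $\mathcal E=\Theta(\lambda)E^Q(\psi,w\lambda,\cdot)$.

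**Lemma 5.5.** *The function $\mathcal E$ is holomorphic in $\lambda\in O$, and*

$$|\mathcal E(y)|\le\exp\big(C|w|(1+|H(y)|)\big).$$

*If $T$ is small and $R=P_Q(F)\gamma$ is active, then*

$$|\Lambda^Q\mathcal E(\gamma g)|\le\exp\big(-\epsilon|w|/2+C(1+N(R))\big).$$

*Proof.* Put $\nu_z=w\lambda+z\rho_L$ for $z\in\mathbb C$, and let $\beta$ run over $\Phi_Q^+\setminus\Phi_L$. For each $\beta$, the condition $|\operatorname{Re}\nu_z(\beta^\vee)|<b$ confines $\operatorname{Re}z$ to an interval of length at most $2b$. So there are $t_-<0<t_+$ outside all these intervals, bounded in terms of $b$ and the root datum.

Let $S_w$ be the set of $\beta$ with $w^{-1}\beta\in S$. For $\beta\in S_w$, we have $|\nu_0(\beta^\vee)|\le C$. For the other $\beta$, we have $w^{-1}\beta\in\Psi\setminus S$. As $r_0$ is large, these satisfy $\operatorname{Re}\nu_z(\beta^\vee)\ge b$ on the strip $t_-\le\operatorname{Re}z\le t_+$. Consider

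$$G(z,y)=e^{-z^{4d}}\prod_{\beta\in S_w}\theta(\nu_z(\beta^\vee))\;E^Q(\psi,\nu_z,y).$$

By the properties of $\theta$, both $G$ and $\Lambda^QG$ are holomorphic in $(\lambda,z)$. For fixed $\lambda$ and $y$, they are bounded on the strip.

On each edge of the strip, choose $s$ such that $\operatorname{Re}(s\nu_z)(\alpha_j^\vee)\ge b$ for $j\in Q\setminus sL$. Then $\operatorname{Inv}(s)\subset S_w$. Consequently

$$\psi'=e^{-z^{4d}}\prod_{\beta\in S_w}\theta(\nu_z(\beta^\vee))\,\mathcal M(s,\nu_z)\psi$$

is bounded on that edge, uniformly in $w$ and $\lambda$. By (E2), $G(z,y)=E^Q(\psi',s\nu_z,y)$.

The first bound therefore holds for $G$ on both edges, by (E1). The second holds there by Lemmas 5.3 and 5.2, since $s$ fixes $h(R)$. The three lines theorem gives both bounds at $z=0$. The remaining factors of $\Theta$ are bounded on $O$. ∎

**Lemma 5.6.** *If $R=P_Q(F)\gamma$ is active, then*

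$$|\Lambda^Q\mathcal E(\gamma g)|\le\exp\big(C|w|(1+N(R))-\eta\,e^{\eta\sqrt{N(R)}}\big).$$

*Proof.* On $M_Q(\mathbf A)$ we have $\Delta\mathcal E=-\zeta^2\mathcal E$ with $|\zeta|\le C|w|$. Thus $\mathcal E(y)e^{\zeta t}$ solves the fixed elliptic equation $(\Delta+\partial_t^2)f=0$. By Lemma 5.5, $\mathcal E$ satisfies (4.1) with $r=C|w|$.

We now use Arthur's decomposition of the truncation operator. Fix a sufficiently regular $T_1$, and let $\Lambda_1^{Q_3}$ denote truncation at $T_1$ of the constant term along $Q_3$. Inserting [Ar1, Lemma 1.5] in the definition of $\Lambda^Q$ gives

$$\Lambda^Q\mathcal E(y)=\sum_{Q_3\subset Q}\ \sum_{\delta\in P_{Q_3}(F)\backslash P_Q(F)}\Gamma_{Q_3}(H(\delta y))\,\Lambda_1^{Q_3}\mathcal E(\delta y).$$

Here $\Gamma_{Q_3}$ is Arthur's function $\Gamma'_{Q_3}(\cdot-T_1,T-T_1)$. It is a bounded, compactly supported function of the component in $\mathbb A_{Q_3}\cap V_Q$ [Ar2, Lemma 2.1].

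Next, expand each $\Lambda_1^{Q_3}$ with the functions $F^{Q_1}\sigma_{Q_1}^{Q_2}$, as in [Ar3, proof of Proposition 13.2]. We obtain a sum, with bounded coefficients, of expressions

$$\sum_{Q_1\subset Q'\subset Q_2}(-1)^{|Q'|}\,\mathcal E_{Q'}(y'),\tag{5.4}$$

indexed by $Q_1\subset Q_2\subset Q_3$ and by residues of type $Q_1$ in $R$.

Let $a'$ be the maximum of $0$ and the $\alpha_j(H(y'))$, $j\in Q_2\setminus Q_1$. By the definition of these functions and [Ar3, Lemma 8.3], for each non-zero coefficient we can choose the representative $y'$ so that

$$\alpha_j(H(y'))\ge-C\ \ (j\in Q_2),\qquad H(y')^Q\in V_++O(1),\qquad|H(y')^Q|\le C(1+a').$$

The second condition shows that the corresponding chamber has depth at most $N(R)+C$. Hence $|H(y')|\le C(1+N(R))$, and there are at most $Ce^{b_0N(R)}$ terms.

By Lemma 2.3, $h(c_R)\le vH(y')$ for some $v\in W_Q$. Since $c_R$ is reduced, the third condition then gives $a(R)\le C(1+a')$. By Corollary 3.2, $a'\ge\eta\sqrt{N(R)}-C$.

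If $a'=0$, then $N(R)$ is bounded and the first bound of Lemma 5.5 suffices. Otherwise, choose $j$ attaining $a'$. Pair $Q'$ with $Q'\setminus\{j\}$ in (5.4), and apply Lemma 4.1. ∎

**Proof of Theorem 1.2.** Multiply the term $(Q,w,R)$ of (5.3) by $\Theta(\lambda)^2$, and put $N=1+N(R)$. The product is holomorphic on $O$. Use Lemma 5.5 if $|w|\ge N^2$, and Lemma 5.6 otherwise. In both cases the product is at most

$$C\exp(-\eta|w|-\eta N^2).$$

By Proposition 3.3, the series converges normally. So the right side of (5.3) is meromorphic on $O$, and by Proposition 5.4 it continues $E(\varphi,\lambda,g)$. The sets $O$ exhaust the tube over $\Omega_J$, and the continuations agree on their convex intersections.

Let $u\in\mathcal W$. It sends $\pm\Psi$ onto the analogous set for $uJ$. It changes the sign of finitely many roots, and it changes heights by a bounded factor. Hence $u\Omega_J=\Omega_{uJ}$.

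By (E2), for $w\in\mathcal W$ with $wJ\subset Q$, the function $E^Q(\mathcal M(w,\lambda)\varphi,w\lambda)$ depends only on $W_Qw$. By the cocycle relation, the bijection $W_Qw\mapsto W_Qwu^{-1}$ identifies the series (5.3) for $(\varphi,\lambda)$ with the one for $(\mathcal M(u,\lambda)\varphi,u\lambda)$. This is the functional equation. ∎

**Remark 5.7.** Every finite subgroup of $W$ is conjugate into some $W_Q$ with $Q$ spherical. Hence $\Psi$ is contained in the union of the $w^{-1}\Phi_Q$, for $w\in\mathcal W^Q$. If $W_J$ has finite normalizer, then $\mathcal W$ and $\Psi$ are finite, so the series is meromorphic for all $\lambda$.

For example, the Feingold–Frenkel algebra has Weyl group $PGL_2(\mathbb Z)$, in which reflections have finite centralizers. Its unramified cuspidal series with $|J|=1$ are therefore meromorphic on all of $\mathbb C^2$.
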